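\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Round}{\textsc{Round}}
\newcommand{\Cuts}{\textsc{Cuts}}
\newcommand{\Minimize}{\textsc{Minimize}}

\title{Convex Optimization in Optimal Memory\\ with a Doubly Logarithmic Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gradient and Lagrangian relaxation methods store a few vectors and take a number of iterations polynomial in $1/\eps$. Cutting plane methods depend on $\eps$ only logarithmically, but they store a matrix. Woodworth and Srebro asked what can be achieved within the memory of the first kind of method.

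We give a randomized algorithm that minimizes any Lipschitz convex function in dimension $n$ using $O(n\log\frac n\eps)$ bits of memory and $(n\log\frac1\eps)^{O(\log\log\frac1\eps)}$ function values. For $\eps\le1/\sqrt n$, this memory is within a constant factor of what is needed to write down the answer. At accuracy $\eps=n^{-q}$ the algorithm makes $n^{O(\log q)}$ queries for $2\le q\le n$, where gradient descent makes $n^{2q}$.

It follows that minimization is much easier than feasibility with a separation oracle, for which gradient descent is known to be nearly optimal at this memory.

The algorithm uses a preconditioner that is never stored. The main step is to show that, for every norm, a constant number of vectors determine a set of points whose gradients detect every direction in which the norm is large.
\end{abstract}

\section{Introduction}

Algorithms for convex programs fall into two families. Lagrangian relaxation and gradient methods \cite{PST} have cheap iterations, and their number typically grows as $\eps^{-2}$. Cutting plane methods need only $O(n\log\frac1\eps)$ iterations, but they maintain an $n\times n$ matrix or a comparable list of constraints. Hazan \cite{Haz} reduced the dependence to $1/\eps$ using gradient steps alone when the constraints are strongly convex. For general constraints his $1/\eps$ method again maintains a matrix. This paper asks how much accuracy can be had without one.

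We consider the program
\begin{equation}\label{eq:program}
f_j(x)\le0\quad\forall j\in[m],\qquad x\in\mathbb S_n,
\end{equation}
where the $f_j$ are convex and $\mathbb S_n$ is the unit simplex. An $\eps$-approximate solution is a point of $\mathbb S_n$ with $\max_jf_j(x)\le\eps$. The underlying task is to find $x$ in the Euclidean unit ball $B$ with
\begin{equation}\label{eq:min}
f(x)\le\min_Bf+\eps,
\end{equation}
where $f:\R^n\to\R$ is convex and $1$-Lipschitz, $|f(0)|\le1$, and $f$ is given by an oracle. Woodworth and Srebro posed the problem of solving \eqref{eq:min} in limited memory, and recorded the two extremes.

\begin{theorem}[\cite{WS}]
With a first-order oracle, \eqref{eq:min} can be solved with $O(n\log\frac1\eps)$ bits and $O(\eps^{-2})$ queries, or with $O(n^2\log^2\frac1\eps)$ bits and $O(n\log\frac1\eps)$ queries. At least $n\log\frac1{2\eps}$ bits are necessary.
\end{theorem}

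They single out linear memory as perhaps the most important regime, and ask whether $\tilde O(n)$ bits allow polynomially many queries.

{\bf Remark 1:} The optimal memory and the optimal number of queries cannot be attained together \cite{MSSV,BZJa,CP,MNS}. These lower bounds on the number of queries are polynomial in $n$.

{\bf Remark 2:} The recursive cutting plane method of \cite{BZJb} uses $O(\frac{n^2}p\log\frac1\eps)$ bits and $O((C\frac np\log\frac1\eps)^p)$ queries, for any $p\in[n]$. In linear memory it improves on gradient descent once $\eps\le n^{-\Omega(n)}$. We know of no published algorithm that improves the $\eps^{-2}$ rate in linear memory for larger $\eps$.

\medskip

No such improvement is possible for the related \emph{feasibility problem}. There one must find a point of a convex subset of $B$ that contains an $\eps$-ball, given only a separation oracle whose answers may vary with time.

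\begin{theorem}[\cite{Bla}]\label{thm:bla}
Let $n$ be large, $n^{-1/2}\ge\eps\ge e^{-n^{o(1)}}$ and $\gamma\in[0,\frac14]$. A randomized algorithm that solves the feasibility problem with probability $9/10$ either uses $n^{1+\gamma}$ bits or makes $n^{-2\gamma}\eps^{-2(1-4\gamma)+o(1)}$ queries.
\end{theorem}

See \cite{YB} for tradeoffs in feasibility problems at high accuracy.

\subsection{Our results}

We show that minimization behaves very differently. Throughout, $n\ge2$, $\eps\le\frac12$ and $L=\log_2(n/\eps)$. We let $D$ be the least power of two above $C_0nL$, where $C_0$ is a large absolute constant.

\begin{theorem}[Main]\label{thm:main}
There is a randomized algorithm for \eqref{eq:min} that queries only values of $f$ and uses $O(n\log\frac n\eps)$ bits of memory. Its numbers of queries and of bit operations are at most
\[
D^{O(\log q)},\qquad\text{where}\quad q=2+\frac{\log(1/\eps)}{\log D}.
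\]
It returns a solution with probability at least $3/4$, and otherwise reports failure.
\end{theorem}

The memory bound counts all work space. Values are read to $O(L)$ bits, and a repeated query gets the same answer. As in \cite{MSSV}, the algorithm has a read-only random tape that is not counted. Appendix \ref{app:tape} replaces the tape, non-uniformly, by $O(nL)$ random bits kept in memory.

The bound is at most $(n\log\frac1\eps)^{O(\log\log\frac1\eps)}$ for $\eps\le1/16$. It is also at most $n^{O_a(1)}\eps^{-a}$ for every fixed $a>0$. At $\eps=e^{-\log^2n}$, for example, minimization takes $n^{O(\log\log n)}$ queries, while by Theorem \ref{thm:bla} feasibility takes $n^{\Omega(\log n)}$ queries in the same memory.

\begin{cor}\label{cor:program}
Suppose that the $f_j$ are $G$-Lipschitz on $\R^n$, that $|f_j(0)|\le G$, and that an oracle evaluates $\max_jf_j$. Within the bounds of Theorem \ref{thm:main}, with $\eps/G$ in place of $\eps$, one can find an $\eps$-approximate solution of \eqref{eq:program} or correctly declare the program infeasible.
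\end{cor}

{\bf Remark:} Theorem \ref{thm:main} falls short of the polynomial bound that Woodworth and Srebro asked for, by the factor $\log q$ in the exponent. It is also randomized, while their formal model is deterministic. The constants are very large, and we make no claim of practicality.

\subsection{Recomputing cuts in place of storing them}

A gradient can be recomputed from the point at which it was taken. This saves nothing unless many useful points share a short description. Blanchard \cite[Section 3.1]{Bla} observed, as an obstacle to lower bounds, that all the pieces of a Nemirovski function reappear under random queries near a point where they meet. We prove a statement of this kind for an arbitrary norm, which may be smooth, polyhedral, or rough at every scale.

We add up many randomly shifted copies of the norm, subtract a random linear function, and take the minimizer $z$. Curvature at $z$ in a given direction can arise in two ways. If many copies contribute to it, the gradients at the shifted points already detect the direction. If only a few contribute, we show that each of them is essentially a function of one linear form, and a constant number of probe directions recover all these forms. The proof rests on the classical fact that the integral of the Hessian determinant is the volume of the gradient image \cite{Gut}.

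These gradients do not round the norm at once. They lower its condition number from $\kappa$ to $\kappa^{1-c}$. Finding $z$ is itself a convex problem, with condition number at most $\sqrt\kappa$. The recursion therefore has doubly logarithmic depth. The precision needed at successive levels decreases geometrically, which keeps the total memory linear.

\section{The general scheme}

We write $|\cdot|$ for the Euclidean norm and put $\beta=D^{20}$. Hidden exponents are absolute and do not depend on $C_0$.

All functions below are exactly convex, and only their values are approximated. A request for a value at $x$ to tolerance $\xi$ has \emph{size} $\log((2+|x|)/\xi)$. The tape supplies independent uniform, Gaussian and two-sided exponential variables, read to the precision required. Each new random choice uses a new part of the tape, and a recomputation rereads the old part.

\begin{defn}
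A norm $\nu$ is \emph{$\kappa$-round} if $|x|/\kappa\le\nu(x)\le|x|$ for all $x$. A convex function $F$ is \emph{$\kappa$-regular} if $|F(0)|\le\kappa$, the set $\{F\le F(0)+1\}$ lies in $\kappa B$, and $F$ is $\kappa$-Lipschitz on $3\kappa B$.
\end{defn}

An \emph{implicit matrix} is a fixed-point matrix given by a stored description and a routine that recomputes any entry, using the oracle and the tape. The routine returns the same entry each time.

\begin{defn}
A vector $g$ is a \emph{cut} for $\nu$ if $|\ip gx|\le2\nu(x)$ for all $x$. A matrix $G$ is \emph{$(\delta,\sigma)$-complete} for $\nu$ if $\nu(x)\le\delta|x|+|Gx|/\sigma$ for all $x$.
\end{defn}

We use three elementary subroutines, which are proved in Appendix \ref{app:sub}. The first two may report failure, but they never return a wrong answer.

\begin{lemma}\label{lem:sub}
\begin{itemize}
\item[(a)] Let $F$ be convex and $1$-Lipschitz, let $y\in\R^n$ and let $\xi\le1/n$. With $O(n)$ evaluations, to tolerance $\xi^{O(1)}$, one can compute a vector within $\xi$ of a subgradient of $F$ at a point within $\xi$ of $y$. The failure probability is at most $\xi$.
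\item[(b)] Let $\Lambda\ge n$, and let $F$ be convex and $\Lambda$-Lipschitz near a box contained in $\Lambda B$. One can minimize $F$ over the box to accuracy $1/\Lambda$ with $\Lambda^{O(1)}$ evaluations and $O(n\log\Lambda)$ bits. The failure probability is at most $1/\Lambda$.
\item[(c)] Let a nonsingular $n\times n$ matrix have $b$-bit entries, with $b\ge\log n$. Any entry of its inverse can be computed to $O(b)$ bits with $(nb)^{O(1)}$ accesses to entries and $O(nb)$ bits.
\end{itemize}
\end{lemma}

The scheme is shown in Figure \ref{fig:scheme}. The procedure \Round\ returns an implicit matrix $P$ such that $\nu\circ P$ is $\beta$-round. Applied to the gauge of a symmetric convex body $S$, after scaling by a power of two, it gives $PB\subset S\subset\beta PB$. The procedure \Minimize\ is a variant of the method of centres \cite{Hua}. Both rely on the following lemma, proved in Section \ref{sec:cuts}.

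\begin{lemma}\label{lem:cuts}
There are absolute constants $c_1>0$ and $C_1$, and a procedure \Cuts, with the following properties. Given a $\kappa$-round norm $\nu$ with $\beta<\kappa\le2^D$, it returns numbers $\delta,\sigma\le1$ and an implicit matrix $G$ with $R=D^{O(1)}$ rows.
\begin{enumerate}
\item Every row is a cut, and $4R\le(\delta\sigma)^2\kappa$. With probability at least $\frac12$, $G$ is $(\delta,\sigma)$-complete.
\item The description of $G$ has $O(n\log\kappa)$ bits. A row costs $D^{O(1)}$ requests to $\nu$, each of size $O(\log\kappa)$.
\item If $\kappa\le D^{C_1}$, then $\delta=D^{-2}$ and \Cuts\ makes no recursive call.
\item If $\kappa>D^{C_1}$, then $D\delta\le\kappa^{-c_1}$. In this case \Cuts\ calls \Round\ twice and \Minimize\ once, on functions whose values cost $D^{O(1)}$ values of $\nu$. Every resulting call to \Round\ has parameter at most $\sqrt\kappa$.
\end{enumerate}
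\end{lemma}

\begin{figure}[ht]
\hrule\vspace{4pt}
{\bf \Round$(\nu,\kappa)$}
\begin{itemize}
\item If $\kappa\le\beta$, return $I$.
\item Let $(G,\delta,\sigma)\leftarrow\Cuts(\nu,\kappa)$, $\mu=(\delta\sigma)^2$ and $Y=\mu(G^\top G+\mu I)^{-1}$. Let $\tilde Y$ be $Y$ rounded so that $\|\tilde Y-Y\|\le1/(4\kappa)$.
\item Evaluate $\nu$ on each column of $\tilde Y$ to tolerance $\delta/4$. If some value exceeds $2\delta$, repeat from the previous step.
\item Let $P_1=4\tilde Y/(D\delta)$ and $P_2\leftarrow\Round(\nu\circ P_1,D\delta\kappa)$. Return $P_1P_2$.
\end{itemize}
\hrule\vspace{4pt}
{\bf \Minimize$(F,\kappa)$}

Let $\Lambda=16n^2\beta$ and $\theta=1/(2\Lambda\sqrt n)$. Start with $x=0$ and a level $v\in[F(0)+\frac12,F(0)+1]$. Repeat:
\begin{itemize}
\item Let $K=\{F\le v\}$ and $S_x=(K-x)\cap(x-K)$. Use \Round\ to get $P$ with $PB\subset S_x\subset\beta PB$.
\item Let $\gamma$ be the gauge of $P^{-1}(K-x)$. Minimize $\gamma$ on each facet of $[-\Lambda,\Lambda]^n$ to accuracy $0.1$, retrying Lemma \ref{lem:sub}(b) until it succeeds. Evaluate $\gamma$ at each result to tolerance $0.1$.
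\item If some result $u$ has computed value below $0.7$, move to $x+Pu/(2n)$.
\item Otherwise compute $\hat\tau\in[\tau/2,\tau]$, where $\tau=v-F(x)$. If $\hat\tau\le\theta/(4\kappa)$, return $x$. If not, lower $v$ by $\hat\tau/2$.
\end{itemize}
\hrule
\caption{Rounding a norm and minimizing a function. All matrices are implicit.}\label{fig:scheme}
\end{figure}

\begin{theorem}\label{thm:general}
Let $D\le\kappa\le(D/\eps)^{O(1)}$. For a $\kappa$-round norm, \Round\ returns $P$ such that $\nu\circ P$ is $\beta$-round. For a $\kappa$-regular function, \Minimize\ returns $x$ with $F(x)\le\min F+1/\kappa$. The outputs are correct for every tape. Both procedures have expected cost
\[
D^{O(\log(2+\log\kappa/\log D))},
\]
and use $O(n\log\kappa)$ bits apart from addresses on the tape.
\end{theorem}

\begin{proof}
{\bf Part 1: correctness of \Round.}
Let $y=Yx$, so that $x=y+G^\top Gy/\mu$. The rows of $G$ are cuts, hence have length at most $2$. Therefore
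\[
|x|\le\kappa\nu(y)+4R\nu(y)/\mu\le2\kappa\nu(y),
\]
and $\nu(\tilde Yx)\ge|x|/(4\kappa)$. If the test is passed, then $\nu(\tilde Yx)\le3\delta\sqrt n|x|$. Thus $\nu\circ P_1$ is $D\delta\kappa$-round, and correctness follows by induction.

We have $\|Y\|\le1$ and $\|GY\|\le\max_s\mu s/(s^2+\mu)=\delta\sigma/2$. If $G$ is complete, this gives $\nu(Yx)\le\frac32\delta|x|$, and the test is passed. So the expected number of attempts is at most two.

\medskip
{\bf Part 2: correctness of \Minimize.}
The set $S_x$ contains $(\tau/\kappa)B$ and lies in $2\kappa B$. The gauge $\gamma$ is $1$-Lipschitz, because $PB\subset K-x$.

Consider a move. We round the new point so finely that it equals $x'=x+\alpha Pu$, where $\alpha=1/(2n)$, $\gamma(u)\le1$ and $|u|\ge\Lambda/2$. Since $x+Pu\in K$, the margin $\tau$ is multiplied by at least $1-\alpha$. The body $S_{x'}$ contains $(1-\alpha)S_x$ and the points $\pm t$, where $t=\alpha Pu$. The $S_x$-gauge of $t$ is at least $\alpha|u|/\beta\ge4n$.

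Let $A$ be the volume of the projection of $S_x$ along $t$. The volume of a convex body is at most its longest chord in a direction times its projection along that direction, and at least $1/n$ of this product. Hence
\[
\operatorname{vol}S_x\le\frac{2|t|}{4n}A,\qquad
\operatorname{vol}S_{x'}\ge\frac{2|t|}{n}(1-\alpha)^{n-1}A\ge2\operatorname{vol}S_x .
\]
Starting from margin $\tau_0$, there are thus at most $n\log_2(2\kappa^2/\tau_0)$ consecutive moves. During them the margin stays above $\tau_0^2/(2\kappa^2)$.

If there is no move, then $\gamma\ge\frac12$ on the boundary of the cube, so $K-x\subset\theta^{-1}S_x$. For a minimizer $x^*$ this gives $x+\theta(x-x^*)\in K$. By convexity,
\[
\tau\ge\tfrac\theta2(v-\min F).
\]
If the procedure returns, then $v-\min F\le4\hat\tau/\theta\le1/\kappa$. Otherwise $v-\min F$ shrinks by a factor $1-\theta/8$, and the new margin is at least $\theta/(8\kappa)$.

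So there are $D^{O(1)}$ iterations, and the margin is always at least $\kappa^{-O(1)}$. In particular \Round\ is called with parameter $\kappa^{O(1)}$. Gauges are evaluated by bisection along a ray. By convexity and the bound on the margin, an error $\xi$ in $F$ displaces the crossing point by at most $\xi\kappa^{O(1)}$.

\medskip
{\bf Part 3: cost.}
Let $T(\kappa)$ bound the expected cost of \Round\ for parameters up to $\kappa$, and also the cost of computing one entry of its output. A value of $\nu$ counts as one step. By Lemmas \ref{lem:sub}(c) and \ref{lem:cuts}, an entry of $P_1$ costs $D^{O(1)}$, and so does a value of $\nu\circ P_1$.

For $\kappa\le D^{C_1}$, each level divides $\kappa$ by $D$, so $T(\kappa)=D^{O(1)}$. For larger $\kappa$, Lemma \ref{lem:cuts} and Part 2 give
\[
T(\kappa)\le D^{O(1)}\,T(\kappa^{1-c_1}),
\]
where we may assume $c_1\le\frac12$. This proves the bound for \Round. The bound for \Minimize\ follows from Part 2.

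\medskip
{\bf Part 4: memory.}
Give an invocation of \Round\ with parameter $\kappa$ the weight $\log\kappa$, and charge to it the calls it makes to \Cuts\ and \Minimize. Along a chain of nested invocations the weights decrease geometrically, apart from at most $C_1$ final terms. Their sum is therefore of the order of the first.

An invocation stores a constant number of vectors and of implicit matrices. A returned matrix is described by the matrices $G$ along one chain, and its entries have $O(\log\kappa)$ bits. So an invocation stores $O(n\log\kappa)$ bits.

Its own requests have size $O(\log\kappa)$. The functions it passes down are built by sums, linear maps and gauges. Each turns a request of size $b$ into requests of size $b+O(\log\kappa)$. Summing along the chain, every request that reaches an invocation of weight $\log\kappa$ has size $O(\log\kappa)$. For large $C_0$ all sizes are at most $D$, which we used in the cost bounds.

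While a value or an entry is being computed, the call stack passes through at most one chain of stored factors and then through the chain of active invocations. It holds a constant number of frames for each, of $O(n\log\kappa)$ bits at weight $\log\kappa$. The geometric sum gives the claim.
\end{proof}

\section{Constructing the cuts}\label{sec:cuts}

A vector within $1/\kappa$ of a subgradient of a $\kappa$-round norm is a cut, and so is the zero vector. Every row below will be of one of these two kinds.

\subsection{Polynomial condition number}

\begin{proof}[Proof of Lemma \ref{lem:cuts} for $\kappa\le D^{C_1}$]
Let $\rho=D^{-3}$. For a standard Gaussian vector $\zeta$, let $x(\zeta)$ minimize $\nu(x)+\frac\rho2|x-\zeta|^2$, and put $g(\zeta)=\rho(\zeta-x(\zeta))$. This is a subgradient of $\nu$ at $x(\zeta)$. Comparison with $x=0$ gives $\nu(x(\zeta))\le\rho|\zeta|^2/2$. Since $\ip gx\ge0$, we also have $|x|\le|\zeta|$ and $|g|\le\rho|\zeta|$.

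The map $g$ is the gradient of the Moreau envelope. Gaussian integration by parts therefore shows that $J=\E[g\zeta^\top]/\rho$ is symmetric. For any $v$ we have $v=Jv+\E[x(\zeta)\ip\zeta v]$. As $\E|\zeta|^4\le3n^2$,
\[
\nu(v)\le|J^\top v|+\rho n|v|.
\]

Take $R=100D^6$ samples $\zeta_i$, and let $\hat J$ be the empirical version of $J$. Then $\E\|\hat J-J\|_F^2\le3n^2/R$. With probability at least $0.96$, both $\|\hat J-J\|\le\rho n$ and $|\zeta_i|\le D/2$ for all $i$. In that case
\[
\nu(v)\le2\rho n|v|+D^4\max_i|\ip{g(\zeta_i)}v| .
\]

Row $i$ of $G$ is $g(\zeta_i)$, computed to within $1/\kappa$ by Lemma \ref{lem:sub}(b). This costs $\kappa^{O(1)}=D^{O(1)}$. The row is zero if the subroutine fails, or if an estimate of $|\zeta_i|$ to within $1$ exceeds $D-1$. With probability at least $0.9$, $G$ is $(D^{-2},D^{-4})$-complete. Finally $4R\le D^{-12}\kappa$, because $\kappa>D^{20}$. Only a tape address is stored.
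\end{proof}

\subsection{Arbitrary condition number}

For a convex function $\phi$, write $\Delta_b\phi(y)=\phi(y+b)+\phi(y-b)-2\phi(y)$. An \emph{$\eta$-subgradient} at $y$ is a vector $p$ with $\phi(x)\ge\phi(y)+\ip p{x-y}-\eta$ for all $x$.

Let $\nu$ be a norm with $\nu\le|\cdot|$, and let $\delta\le1$ satisfy $\beta\ge C_0n\log_2(\beta/\delta)$. Put
\[
\lambda=\delta^2\beta^{-12},\qquad h=\lambda^4,\qquad N=\beta^{46}.
\]
Let $\phi$ be the convolution of $\nu$ with a smooth probability density supported in $h^3B$. It is used only in the analysis. Fix a matrix $M$ with
\begin{equation}\label{eq:M}
|Mx|\le\nu(x)+\sqrt\lambda|x|\le\beta|Mx|\qquad\text{for all }x.
\end{equation}
Draw $w_1,\dots,w_N$ independently with density $2^{-n}e^{-\|w\|_1}$. Draw $c$ uniformly from $Q=M^\top[-a,a]^n$, where $a=1/(2\sqrt n)$. Define
\[
F(x)=\frac1N\sum_{j}\phi(x+w_j)+\frac\lambda2|x|^2,\qquad
z=\arg\min_x\{F(x)-\ip cx\},\qquad
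S=\{b:\Delta_bF(z)\le h\}.
\]
Let $P$ be any matrix with $PB\subset S\subset4\beta PB$. The \emph{probes} are $e_i=\beta^3P\omega_i$ for $i\le50$, where the $\omega_i$ are uniform in $[-1,1]^n$ and independent of everything else.

\begin{lemma}\label{lem:main}
With probability at least $0.8$ the following holds. Choose any $(h/100)$-subgradient of $\phi$ at each of the $101N$ points $z+w_j$ and $z+w_j\pm e_i$. Then for every $v$ with $\nu(v)\ge\delta|v|$, one of the chosen vectors $p$ satisfies $|\ip pv|\ge h|v|/50$.
\end{lemma}

The shifts $w_j$ are on the tape, so the points are determined by $z$ and the fifty probes. We first complete the construction and then prove the lemma.

\begin{proof}[Proof of Lemma \ref{lem:cuts} for $\kappa>D^{C_1}$]
Let $\delta$ be a power of two within a factor two of $\kappa^{-2c_1}$. Let $\tilde F$ be $F$ with $\nu$ in place of $\phi$, and let $\bar w=\frac1N\sum_j|w_j|$. If an estimate of $\bar w$ to within $1$ exceeds $\beta/5-1$, return $G=0$. This has probability at most $0.01$, since $\E|w|\le\sqrt{2n}$. Otherwise proceed as follows.

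\begin{itemize}
\item Call \Round\ on $(\nu+\sqrt\lambda|\cdot|)/2$, obtaining $P_0$. Then $M=(2/\beta)P_0^{-1}$ satisfies \eqref{eq:M}. Compute $c$ to within $h^3$ by Lemma \ref{lem:sub}(c).
\item The function $\tilde F-\ip c\cdot$ is $h^{-3}$-regular. Call \Minimize\ on it, obtaining $\tilde z$. By $\lambda$-strong convexity, $|\tilde z-z|\le h/1000$.
\item Call \Round\ on the gauge of $\tilde S=\{b:\Delta_b\tilde F(\tilde z)\le h\}$, which lies between $(h/3)B$ and $B$. The second differences defining $S$ and $\tilde S$ differ by at most $h$, and $\Delta_{b/2}\le\Delta_b/2$. So $S\subset2\tilde S$ and $\tilde S\subset2S$, and half the returned matrix is a valid $P$. Compute the probes to within $h/1000$.
\item Store $\tilde z$ and the probes, and discard both matrices.
\end{itemize}

The $R=101N$ rows of $G$ are the outputs of Lemma \ref{lem:sub}(a) for $\nu$, with $\xi=1/\kappa$, at the computed points. A row is zero if that subroutine fails. Put $\sigma=h/128$.

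Every call to \Round\ above, including those inside \Minimize, has parameter $h^{-O(1)}=(\beta/\delta)^{O(1)}$. Choose $c_1$ small and then $C_1$ large. Then these parameters are at most $\sqrt\kappa$, and also $4R\le(\delta\sigma)^2\kappa$ and $D\delta\le\kappa^{-c_1}$.

With probability at least $1-R/\kappa\ge0.99$ no row fails. Each row is then within $1/\kappa$ of a subgradient of $\nu$ at a point within $h/400$ of the exact point. Such a subgradient is an $(h/100)$-subgradient of $\phi$ at the exact point. By Lemma \ref{lem:main}, with total probability at least $\frac12$, the inequality $\nu(v)\ge\delta|v|$ implies $|Gv|\ge\sigma|v|\ge\sigma\nu(v)$. Thus $G$ is complete.
\end{proof}

\subsection{Proof of Lemma \ref{lem:main}}

The function $\phi$ is smooth, convex and $1$-Lipschitz. It satisfies $|\phi-\nu|\le h^3$ and $\ip{\nabla\phi}x\le\nu(x)$. Write $y_j=z+w_j$, and put
\[
\bar F(x)=\E\,\phi(x+w)+\tfrac\lambda2|x|^2,\qquad\bar H=\nabla^2\bar F .
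\]
Integration by parts gives $\lambda I\preceq\bar H\preceq2I$. For every nonnegative function $\Theta$, the form of the density gives
\begin{equation}\label{eq:shift}
\E\,\Theta(x'+w)\le e^{\|x-x'\|_1}\,\E\,\Theta(x+w).
\end{equation}
In particular $\bar H(x')\preceq e^{\|x-x'\|_1}\bar H(x)$. We write $\|b\|=(b^\top\bar H(z)b)^{1/2}$, with dual norm $\|\cdot\|_*$.

Put $|p|_M=|M^{-\top}p|$. By \eqref{eq:M} we have $\|M\|\le2$, $|\nabla\phi|_M\le\beta$ and $|p|_M\le\beta|p|/\sqrt\lambda$. For $c\in Q$ we have $\ip cz\le\frac12(\nu(z)+\sqrt\lambda|z|)$. Comparing the objective at $z$ and at $0$ gives $\nu(z)+\sqrt\lambda|z|\le4\bar w+2$. Hence, when $\bar w\le\beta/5$,
\begin{equation}\label{eq:z}
|Mz|\le\nu(z)+\sqrt\lambda|z|\le\beta .
\end{equation}
The same bound holds for the minimizer of $\bar F-\ip c\cdot$.

Let $Q^-=(1-\frac1{100n})Q$. Let $\tr_k$ denote the $k$th elementary symmetric function of the eigenvalues.

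\begin{claim}\label{cl:volume}
Let $\Phi$ be $F$ or $\bar F$, let $c$ be uniform in $Q'\in\{Q,Q^-\}$, and let $z(c)=(\nabla\Phi)^{-1}(c)$. Let $\psi$ be smooth and convex, with $|\nabla\psi(z(c))|_M\le s$ on $Q'$. Then for $k=1,2$,
\[
\E_c\,\tr_k\big(\nabla^2\Phi(z)^{-1}\nabla^2\psi(z)\big)\le(s\beta^2)^k/100 .
\]
\end{claim}

\begin{proof}
Let $t=1/(4sn^{3/2})$. The map $c\mapsto c+t\nabla\psi(z(c))=\nabla(\Phi+t\psi)(z(c))$ is injective, and it sends $Q'$ into $(1+\frac1n)Q'$. Its Jacobian determinant is $\det(I+t\nabla^2\Phi^{-1}\nabla^2\psi)$, which is at least $t^k\tr_k(\nabla^2\Phi^{-1}\nabla^2\psi)$. Comparing volumes bounds the expectation by $e\,t^{-k}$.
\end{proof}

\noindent{\bf Step 1: the body $S$ is small.}
We show that with probability at least $0.94$,
\begin{equation}\label{eq:small}
\|b\|\le\beta^3\sqrt h\qquad\text{for all }b\in S.
\end{equation}
Fix shifts with $\bar w\le\beta/5$, an event of probability at least $0.99$. Let $F^*$ be the convex conjugate of $F$. By \eqref{eq:z}, $|\nabla\bar F(z)|_M\le2\beta^2$. Claim \ref{cl:volume} with $\Phi=F$ and $\psi=\bar F$ gives
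\[
\E_c\tr\big(\bar H(z)\nabla^2F^*(c)\big)\le\beta^4/50 .
\]

Divide $[-a,a]^n$ into equal cubes with side between $\lambda/(8n)$ and $\lambda/(4n)$. Call their images in $Q$ cells. Since $z(c)$ is $(1/\lambda)$-Lipschitz, it varies by at most $\frac12$ in $\ell_1$ over a cell. So on a cell, $\bar H(z(c))$ is within a factor two of its value $H_0$ at the centre.

Let $t=\sqrt h/\beta^2$, and let $U$ consist of the columns of $tH_0^{1/2}$ and their negatives. For $u\in U$ we have $|u|_M\le\sqrt{h/\lambda}=\lambda^{3/2}$. Hence for a $0.99$ fraction of the points $c$ of the cell, all of $c+U$ lies in the cell. For such $c$ put
\[
B_u(c)=F^*(c+u)-F^*(c)-\ip uz=\int_0^1(1-s)\,u^\top\nabla^2F^*(c+su)\,u\,ds .
\]
The integral of $\sum_uB_u$ over these points is at most $t^2\int_{\rm cell}\tr(H_0\nabla^2F^*)$. Summing over cells, the mean of $\sum_uB_u$ is at most $2t^2\beta^4/50=h/25$. Thus $\sum_uB_u\le h$, outside a further event of probability $0.04$.

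Fenchel's inequality gives $F(z+b)\ge F(z)+\ip{c+u}b-B_u$. Adding the same inequality for $-b$ and $-u$ gives $\Delta_bF(z)\ge2\ip ub-h$. For $b\in S$ it follows that $|\ip ub|\le h$ for all $u\in U$. So $\|b\|^2\le2nh^2/t^2\le\beta^6h$, which is \eqref{eq:small}.

\medskip
\noindent{\bf Step 2: the law of the shifts given $z$.}
Put $H_j=\nabla^2\phi(y_j)+\lambda I$, and let $\pi$ be the density of $w$. Changing variables from $c$ to $z$, the joint density of $(z,w_1,\dots,w_N)$ is
\[
\frac{\mathbf 1[\nabla F(z)\in Q]}{\operatorname{vol}Q}\,\det\Big(\frac1N\sum_jH_j\Big)\prod_j\pi(w_j).
\]
Let $\mathcal D$ be the mixed discriminant \cite{Bap}. It is symmetric, multilinear, and nonnegative on positive semidefinite matrices. It satisfies $\mathcal D(A,\dots,A)=\det A$ and $\mathcal D(A',A,\dots,A)=\det A\cdot\tr(A^{-1}A')/n$. Hence
\[
\det\Big(\frac1N\sum_jH_j\Big)\ge N^{-n}\sum_{j_1,\dots,j_n\ \rm distinct}\mathcal D(H_{j_1},\dots,H_{j_n}).
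\]

Define a second law $\mathbb Q$ as follows. Take $z=(\nabla\bar F)^{-1}(c)$ with $c$ uniform in $Q^-$. Select $n$ distinct indices at random. Given $z$, draw their shifts with density $\mathcal D(H_{j_1},\dots,H_{j_n})/\det\bar H(z)$ relative to $\pi^{\otimes n}$. Draw the other, \emph{free}, shifts independently from $\pi$. Given $z$, a selected shift has marginal density
\begin{equation}\label{eq:marginal}
\pi(w)\,\tr\big(\bar H(z)^{-1}(\nabla^2\phi(z+w)+\lambda I)\big)/n .
\end{equation}

We have $\operatorname{vol}Q^-\ge0.99\operatorname{vol}Q$ and $N(N-1)\cdots(N-n+1)\ge0.99N^n$. So on the event $\nabla F(z)\in Q$, the true density is at least $0.98$ times that of $\mathbb Q$.

Under $\mathbb Q$ this event has probability at least $0.99$. Indeed, the selected shifts contribute at most $2n\beta/N$ to $|\nabla F(z)-\nabla\bar F(z)|_M$. The free shifts contribute a centred vector with mean square at most $\beta^2/N$. A deviation of at most $a/(100n)$ suffices. Therefore every event $\mathcal A$ satisfies
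\begin{equation}\label{eq:transfer}
\Pr[\mathcal A]\ge0.98\,(\mathbb Q[\mathcal A]-0.01).
\end{equation}

Apply Claim \ref{cl:volume} with $\Phi=\bar F$ and $s=\beta$. Take first $\psi(x)=\frac12|Mx|^2$, and then $\psi=\phi(\cdot+w)$ for each $w$. By Markov's inequality, each of the following has $\mathbb Q$-probability at least $0.99$:
\begin{align}
&|Mb|^2\le\beta^3\|b\|^2\quad\text{for all }b,\label{eq:lower}\\
&\E_w\tr_2\big(\bar H(z)^{-1}\nabla^2\phi(z+w)\big)\le\beta^6.\label{eq:second}
\end{align}

\medskip
\noindent{\bf Step 3: every copy is nearly one-dimensional.}
Put
\[
\eta=\frac{Nh}{4\beta},\qquad r=\frac{\eta}{\beta^9\sqrt h},
\]
and let $K(y)$ be the set of $\eta$-subgradients of $\phi$ at $y$. Call $y$ \emph{bad} if $K(y)$ contains a two-dimensional disc of radius $r$ in the norm $\|\cdot\|_*$. We show that, given $z$ satisfying \eqref{eq:second}, no $y_j$ is bad with $\mathbb Q$-probability at least $0.99$. The estimate comes from the plane.

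\begin{claim}\label{cl:plane}
Let $f:\R^2\to\R$ be smooth, convex and Lipschitz. Let $r'>0$, $\rho=\eta/r'$ and $\square=[-\rho,\rho]^2$. Let $\Omega$ be the set of points of $\square$ whose $\eta$-subgradients contain a disc of radius $r'$, and put $\mu=\int_{3\square}\det\nabla^2f$. Then
\[
\operatorname{area}\Omega\le\frac{6\rho^2\mu}{r'^2},\qquad\int_\Omega\partial_1^2f\le\frac{40\rho\mu}{r'} .
\]
\end{claim}

\begin{proof}
For $y\in\Omega$, let $K_y$ be its set of $\eta$-subgradients. Let $K'_y$ be $K_y$ shrunk by one half towards the centre of the disc. Each $p\in K'_y$ is the centre of a disc of radius $r'/2$ in $K_y$, so
\[
f(x)-\ip px\ge f(y)-\ip py+\tfrac{r'}2|x-y|-\eta .
\]
Hence $f-\ip p\cdot$ has a minimizer within $2\rho$ of $y$. Thus $K_y'\subset\nabla f(3\square)$, a set of area at most $\mu$. If $\Omega$ is nonempty, then $\mu\ge\operatorname{area}K'_y\ge3r'^2/4$. This gives the first bound.

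Let $I_y$ be the projection of $K_y$ on the first axis. It contains $\partial_1f(y)$. The set $K_y$ contains a vertical segment of length $2r'$, so $\operatorname{area}K'_y\ge r'|I_y|/4$. By Vitali's covering lemma, some disjoint intervals among the $I_y$ have total length at least $\frac15|\bigcup I_y|$. The corresponding sets $K'_y$ are disjoint. So $|\bigcup I_y|\le20\mu/r'$.

On a horizontal line $\partial_1f$ is nondecreasing. The integral of $\partial_1^2f$ over the part of $\Omega$ on that line is therefore at most $|\bigcup I_y|$. Integrating over the lines gives the second bound.
\end{proof}

Use coordinates in which $\bar H(z)=I$, and write $H=\nabla^2\phi$ in them. Let $u,u'$ be independent standard Gaussian vectors, and let $r'=c_0r$ for a small absolute constant $c_0$. Let $\chi(y)$ be the indicator that both of the following hold:
\begin{itemize}
\item $\|u\|,\|u'\|\le10\sqrt n$;
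\item the $\eta$-subgradients at the origin of $(s,s')\mapsto\phi(y+su+s'u')$ contain a disc of radius $r'$.
\end{itemize}
Those subgradients include $(\ip pu,\ip p{u'})$ for every $p\in K(y)$. A $2\times2$ Gaussian matrix has least singular value at least $c_0$ with probability $0.99$. So for bad $y$ we have $\E_{u,u'}\chi(y)\ge11/12$. Since $\E(u^\top Hu)^2\le3(\tr H)^2$, Cauchy--Schwarz then gives
\[
\E_{u,u'}[\chi(y)\,u^\top H(y)u]\ge\tfrac12\tr H(y).
\]

Fix $u,u'$ of length at most $10\sqrt n$. Apply Claim \ref{cl:plane} to $f(s,s')=\phi(z+w+su+s'u')$, and average over $w$. In the original coordinates, a displacement from $3\square$ has $\ell_1$-length $O(\rho n/\sqrt\lambda)=O(n\beta^9\lambda^{3/2})$, which is at most $1$. By \eqref{eq:shift}, the mean of each integrand is within a factor $e$ of its mean at the origin. With $\vartheta=\eta/r^2$ we obtain
\[
\E_w\chi=O(\vartheta^2)\,\E_wJ,\qquad\E_w[\chi\,u^\top Hu]=O(\vartheta)\,\E_wJ,
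\]
where $J=(u^\top Hu)(u'^\top Hu')-(u^\top Hu')^2\ge0$ and everything is evaluated at $z+w$. Now $\E_{u,u'}J=2\tr_2H$. Averaging over $u,u'$ and using \eqref{eq:second},
\[
\Pr_w[z+w\text{ is bad}]=O(\vartheta^2\beta^6),\qquad
\E_w[\mathbf 1_{\rm bad}\tr H]=O(\vartheta\beta^6).
\]
By \eqref{eq:marginal}, the probability that some $y_j$ is bad is $O(\beta^6(N\vartheta^2+\vartheta))$. As $\vartheta=4\beta^{19}/N$, this is $O(\beta^{-2})$, which is at most $0.01$.

\medskip
\noindent{\bf Step 4: curvature shared by many copies is detected.}
Fix an $(h/32)$-net of $n^{-1/2}B$ with at most $(65/h)^n$ points. We show that with $\mathbb Q$-probability at least $0.99$, every net point $v'$ has the following property:
\begin{quote}
$(*)$ If $\Delta_{v'}\phi(y_j)\ge h/8$ for at least $\beta$ indices $j$, then $\phi(y_j)-\phi(y_j\mp v')\ge h/16$ for some $j$ and some sign.
\end{quote}

Condition on $z$, and let $\varpi=\Pr_w[\Delta_{v'}\phi(z+w)\ge h/8]$. Suppose first that $\varpi\le\beta/(20N)$. The hypothesis of $(*)$ needs at least $\beta/2$ free indices, and this has probability at most $(e/10)^{\beta/2}$.

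Otherwise, for one sign, $\phi(z+w\pm v')-\phi(z+w)\ge h/16$ with probability at least $\beta/(40N)$. Since $\|v'\|_1\le1$, inequality \eqref{eq:shift} shows that each free index satisfies the conclusion of $(*)$ with probability at least $\beta/(110N)$. All of them fail with probability at most $e^{-\beta/200}$.

A union bound over the net completes the step, because $\beta\ge C_0n\log_2(\beta/\delta)$.

\medskip
\noindent{\bf Step 5: the probes.}
Let $k_j$ be a longest vector of $K(y_j)-K(y_j)$ in the norm $\|\cdot\|_*$. We have
\[
\max_{b\in S}\ip{k_j}b\le4\beta\sqrt n\,\|P^\top k_j\|_\infty .
\]
Also $\Pr[|\ip p\omega|<s\|p\|_\infty]\le s$ for $\omega$ uniform in $[-1,1]^n$. So a single probe $e$ satisfies
\begin{equation}\label{eq:probe}
|\ip{k_j}e|\ge6\max_{b\in S}\ip{k_j}b
\end{equation}
except with probability $1/\beta$. With probability at least $1-N\beta^{-50}\ge0.99$, every $j$ has such a probe. Every probe lies in $\beta^4S$.

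By \eqref{eq:transfer}, inequality \eqref{eq:lower} and the conclusions of Steps 3 and 4 hold together with true probability at least $0.93$. Adding Steps 1 and 5 leaves probability at least $0.8$. We assume all these events from now on.

\medskip
\noindent{\bf Step 6: conclusion.}
We need two facts about $K=K(y)$. The first is immediate from the definition:
\begin{equation}\label{eq:width}
\ip kb\le\Delta_b\phi(y)+2\eta\qquad\text{for all }k\in K-K .
\end{equation}

\begin{claim}\label{cl:chord}
Suppose $\Delta_b\phi(y)\ge\eta$, and let $p_\pm$ be $\xi$-subgradients at $y\pm b$. Then for some $t\in(0,1]$, the vector $k=t(p_+-p_-)$ lies in $K-K$ and satisfies $\ip kb\ge\eta-2\xi$.
\end{claim}

\begin{proof}
The vector $p_\pm$ is an $\eta_\pm$-subgradient at $y$, where $\eta_\pm=\xi+\phi(y)-\phi(y\pm b)\pm\ip{p_\pm}b\ge0$. Put $E=\ip{p_+-p_-}b+2\xi$. Then $\eta_++\eta_-=E-\Delta_b\phi(y)$, so $E\ge\eta$ and $\eta_\pm\le E$. With $t=\eta/E$, both vectors $(1-t)\nabla\phi(y)+tp_\pm$ lie in $K$. Their difference $k$ has $\ip kb=\eta-2t\xi$.
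\end{proof}

Let $v\ne0$ satisfy $\nu(v)\ge\delta|v|$, and scale it so that $\Delta_vF(z)=h$. Then $|v|\le\sqrt{h/\lambda}\le n^{-1/2}$. It suffices to find a chosen vector $p$ with $|\ip pv|\ge h/50$. By \eqref{eq:M}, \eqref{eq:lower} and \eqref{eq:small},
\[
\lambda|v|^2\le\lambda\delta^{-2}\beta^2|Mv|^2\le\lambda\delta^{-2}\beta^{11}h\le h/2 .
\]
Hence $\sum_j\Delta_v\phi(y_j)\ge Nh/2$.

\emph{Case 1: every term is less than $\eta$.} The terms that are at least $h/4$ sum to at least $Nh/4=\beta\eta$. So there are at least $\beta$ of them. The nearest net point $v'$ then satisfies the hypothesis of $(*)$. For the index $j$ that $(*)$ provides, the vector $p$ chosen at $y_j$ has $|\ip p{v'}|\ge h/16-h/100$. Since $|p|\le1$,
\[
|\ip pv|\ge\frac h{16}-\frac h{100}-\frac h{32}\ge\frac h{50}.
\]

\emph{Case 2: $\Delta_v\phi(y_j)\ge\eta$ for some $j$.} Let $K=K(y_j)$. Take a diameter of $K$ in the norm $\|\cdot\|_*$ with difference vector $k_j$. A point of $K$ at distance $d$ from its line forms with it a triangle of inradius at least $d/3$. Since $y_j$ is not bad, $K$ lies within $3r$ of that line. So every $k\in K-K$ can be written as $\alpha k_j+k'$ with $|\alpha|\le1$ and $\|k'\|_*\le6r$. By \eqref{eq:small},
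\begin{equation}\label{eq:rest}
|\ip{k'}b|\le6\eta/\beta^6\qquad\text{for all }b\in S .
\end{equation}

Claim \ref{cl:chord} with $b=v$ and $\xi=0$, together with \eqref{eq:rest}, gives $|\ip{k_j}v|\ge\eta/2$. Take a probe $e$ satisfying \eqref{eq:probe}. Then $|\ip{k_j}e|\ge3\eta$, so $\Delta_e\phi(y_j)\ge\eta$ by \eqref{eq:width}.

For $b\in S$ we have $\Delta_b\phi(y_j)\le Nh=4\beta\eta$. Since $e\in\beta^4S$, inequality \eqref{eq:width} also gives $|\ip{k_j}e|\le8\beta^5\eta$.

Apply Claim \ref{cl:chord} with $b=e$ to the vectors $p_\pm$ chosen at $y_j\pm e$. It yields $k=t(p_+-p_-)=\alpha k_j+k'$ with $\ip ke\ge3\eta/4$. By \eqref{eq:rest}, $|\ip{k'}e|\le\eta/4$. Hence $|\alpha|\ge1/(16\beta^5)$, and
\[
|\ip{p_+-p_-}v|\ge|\ip kv|\ge\frac\eta{32\beta^5}-\frac{6\eta}{\beta^6}\ge h .
\]
One of $p_\pm$ therefore has $|\ip pv|\ge h/2$. This proves Lemma \ref{lem:main}. \qed

\section{Applications}

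\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $F(x)=f(x)+2\operatorname{dist}(x,B)$, and let $\Pi$ be the projection onto $B$. Then $F(x)\ge f(\Pi x)+\operatorname{dist}(x,B)$. So $\min F=\min_Bf$, and $F$ is $\kappa$-regular for $\kappa=\max(D,2/\eps)$. Run \Minimize, and return the projection of its output, rounded to within $\eps/2$ inside $B$.

Stop the run and report failure if its cost exceeds four times the bound on its expectation in Theorem \ref{thm:general}. This happens with probability at most $\frac14$.

A tape address or a counter now has $O(\log D\log q)$ bits, and $O(\log q)$ of them are held at once. They take $O(q\log D)=O(L)$ bits in all. The rest of the memory is $O(n\log\kappa)=O(nL)$ bits.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:program}]
Argue in the same way with $F(x)=\max_jf_j(x)/G+2\operatorname{dist}(x,\mathbb S_n)$. Projection onto the simplex can be done by sorting, in linear space \cite{Haz}. We obtain $x\in\mathbb S_n$ whose largest constraint value is within $\eps/4$ of the least possible. Evaluate that value to tolerance $\eps/4$. If the result is at most $3\eps/4$, return $x$. Otherwise $\min_{\mathbb S_n}\max_jf_j>0$, and the program is infeasible.
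\end{proof}

\appendix

\section{Elementary subroutines}\label{app:sub}

None of these is new. Part (a) follows the finite difference idea of \cite{LSV}. Part (c) combines Le Verrier's method \cite{Csa} with Chinese remaindering, and a more efficient linear-space solver appears in \cite{LNY}.

\begin{proof}[Proof of Lemma \ref{lem:sub}]
(a) Take $y'$ uniform in $y+[0,\xi/n]^n$, and let $s=\xi^3/(8n^3)$. Let $d_i^+$ and $d_i^-$ be the forward and backward difference quotients at $y'$ in coordinate $i$, with step $s$. Every subgradient $p$ at $y'$ has $d_i^-\le p_i\le d_i^+$.

The derivative of $F$ along a line is monotone and lies in $[-1,1]$. Integrating over coordinate $i$ therefore gives $\E(d_i^+-d_i^-)\le2sn/\xi$. By Markov's inequality, all $n$ gaps are at most $\xi/(4n)$ with probability at least $1-\xi$.

Compute the quotients to within $\xi/(10n)$. Return the forward quotients if every computed gap is at most $\xi/(2n)$, and report failure otherwise. A returned vector is within $\xi$ of $p$.

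(b) Run the projected subgradient method for $\Lambda^{O(1)}$ steps, and return the average iterate. Obtain gradients from (a), applied to $F/\Lambda$, with $\xi$ a sufficiently high power of $1/\Lambda$. Round the iterates to a sufficiently fine grid of spacing $\Lambda^{-O(1)}$. Each gradient satisfies the subgradient inequality on the box up to an error $O(\xi\Lambda^2)$. The standard analysis then applies, and the rounding errors are handled as in \cite[Appendix A]{WS}. Report failure if any call to (a) fails.

(c) Scale the matrix to have integer entries. By Cramer's rule it suffices to compute determinants, which have $O(nb)$ bits by Hadamard's inequality.

Let $A$ be the matrix whose determinant is wanted, and let $p>n$ be a prime. The traces of $A,A^2,\dots,A^n$ modulo $p$ can be computed by repeated matrix-vector products in $O(n\log p)$ bits. Newton's identities then give $\det A$ modulo $p$.

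The primes between $n$ and a large constant multiple of $nb$ have product exceeding twice Hadamard's bound. Combine the residues one prime at a time. This uses $O(nb)$ bits.
\end{proof}

\section{Removing the random tape}\label{app:tape}

We use Newman's argument \cite{New}. The algorithm of Theorem \ref{thm:main} queries only points with $O(L)$-bit coordinates, and it reads $O(L)$ bits of each value. Its behaviour therefore depends on $f$ through one of at most $\exp(2^{O(nL)})$ tables.

For each table, a random tape leads to an answer with probability at least $\frac34$. By Hoeffding's inequality and a union bound, there is a list of $2^{O(nL)}$ tapes such that, for every table, at least two thirds of them lead to an answer. Every answer is correct.

Build the list into the algorithm, and keep a random index into it in memory. The index takes $O(nL)$ bits. This gives the same memory and query bounds in the model of \cite{WS}, with a random initial memory state as the only source of randomness. Repeating upon failure raises the success probability to any constant below one.

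\end{document}
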